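\documentclass[a4paper,leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\NN{\mathcal N}
\newcommand\Eb{E^\flat}
\newcommand\dn{|\partial_n v|^2}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title{Critical mass blow-up at the boundary\\ for the $L^2$-critical NLSE on a plane domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing cubic Schr\"odinger equation with Dirichlet conditions on a
plane domain. We construct a smooth exterior domain and a solution, having exactly
the mass of the ground state, that blows up in finite time at a point of the
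boundary. This answers a question left open by Banica in 2004. The proof is based
on a Gagliardo--Nirenberg inequality with a mass defect, which forces a collapsing
soliton to rebound.
\end{abstract}

\noindent{\small Keywords: Nonlinear Schr\"odinger equation, critical mass, blow-up,
Dirichlet problem.}

\section{Introduction}
This paper deals with the location of singularities for the \emph{critical} NLS equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^2u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^2$ is a domain with compact boundary of class $C^\infty$.
The flow preserves the mass $\|u\|_2^2$ and the energy
\[
E(u)=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4 .
\]
Let $Q\in H^1(\R^2)$ be the positive radial solution of $-\Delta Q+Q=Q^3$, and let
$M=\|Q\|_2^2$ be the \emph{critical mass}. The sharp Gagliardo--Nirenberg
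inequality \cite{W1} can be written as
\begin{equation}\label{GN}
E(f)\ge\frac{\theta}{2M}\|\nabla f\|_2^2,\qquad \theta=M-\|f\|_2^2 ,
\end{equation}
so solutions of mass less than $M$ are global. Solutions of mass $M$ may blow up at
interior points \cite{BGT}. Banica \cite{Ba}, working on bounded and unbounded
domains, proved that a solution of mass $M$ concentrating \emph{on the boundary} at
time $T$ would have to blow up faster than $(T-t)^{-1}$. She excluded such
solutions in special geometries, such as the half-plane, and left open whether
they can exist at all.

We prove that they can (Theorem~\ref{ext}). Our domain is the exterior of a smooth
obstacle, and the gradient of the solution grows at least like $e^{c/(T-t)}$.

It is convenient to describe the solution with time reversed. A soliton emerges
from a boundary point and travels along the tangent line with essentially constant
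speed. The boundary carries a sequence of small teeth accumulating at that point,
and at each tooth the following happens.
\begin{itemize}
\item[(a)] The boundary approaches the soliton faster and faster, and
\emph{compresses} it.
\item[(b)] The boundary recedes abruptly, and the soliton goes on \emph{collapsing}.
\item[(c)] The soliton \emph{rebounds} with a fixed fraction of its speed of collapse,
and is much wider at the next tooth than it was at this one.
\end{itemize}

The main difficulty is (c). Here we use an idea of Adami, Serra and Tilli
\cite[Lemma 4.4]{AST}, who studied ground states on metric graphs. They alter the
tail of a function so as to discard a mass $\theta$, and apply the sharp Euclidean
inequality to what remains: the gain in $\theta$ restores coercivity even at the
critical mass. We do this at each time, with a cutoff that follows the soliton.
Inserted in a virial identity, the gain becomes a repulsive force of order
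$\theta/\la^3$ acting on the width $\la$. This force could be too weak if the energy
of the collapse were carried away by waves of very high frequency and very small
mass, and we show that this does not happen.

Steps (a)--(c) are carried out for masses below $M$, with uniform estimates, and
work on bounded domains as well. When we pass to the limit, some collapses might
become complete. We rule this out by unique continuation, for which $\Omega$ must
contain a half-plane. Thus we do not settle the question within the class of bounded
domains, where we only obtain an alternative (Theorem~\ref{bdd}). Note also that
our boundary is not analytic.

\medskip
On $\R^2$, blow-up solutions of mass $M$ were classified by Merle \cite{Me}, and they
all have the rate $(T-t)^{-1}$. Inhomogeneous equations are treated in
\cite{BCD,RS}, and solutions that nearly collapse and then spread appear in
\cite{MRS}. On domains, the constructions in \cite{BGT,PR,Go} all give interior
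singularities. To our knowledge, no boundary singularity of critical mass has been
exhibited before for \eqref{nls}. The shape of our boundary is inspired by Taylor's
example \cite{Ta} of a ray with infinitely many reflections near a flat point. In (c)
we use a smoothed energy in the spirit of \cite{CKSTT}, and estimate its variation
by the commutator argument of Constantin, E and Titi \cite{CET}.

Section~2 collects the tools. Section~3 contains the statements and the definition
of the domain. The passage over one tooth is analysed in Section~4, and the proofs
are completed in Section~5.

\section{Notation and preliminary results}
Functions in $H^1_0(\Omega)$ are extended by zero. We set
\[
\langle f,h\rangle=\operatorname{Re}\int f\bar h,\qquad j(f)=\operatorname{Im}(\bar f\nabla f),
\qquad \|f\|_\la^2=\la^2\|\nabla f\|_2^2+\|f\|_2^2 .
\]

By \cite{An}, the linear Dirichlet flow maps $H^1_0(\Omega)$ into
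$L^4(0,1;W^{s,4})$ for $s<5/8$, hence into $L^4(0,1;C^{1/10})$. The usual contraction
argument then gives the following \emph{local theory}. Data with
$\|u_0\|_{H^1}\le B$, where $B\ge1$, generate a solution for $|t|\le c_\Omega B^{-4}$, with norm at
most $C_\Omega B$ in $C_tH^1_0\cap L^4_tC^{1/10}$, and on this ball the flow is Lipschitz
for the $L^2$ norm. Data in $C_c^\infty(\Omega)$ with mass less than $M$ generate
global $H^2$ solutions (\cite{BG} and \eqref{GN}), which we call \emph{subcritical solutions}.

If $\|f\|_2^2\le M$ and $\psi$ is real and Lipschitz, then $E(e^{is\psi}f)\ge0$ for all
$s\in\R$. This gives Banica's inequality \cite{Ba}
\begin{equation}\label{ban}
\Big(\int\nabla\psi\cdot j(f)\Big)^2\le 2E(f)\int|\nabla\psi|^2|f|^2 .
\end{equation}

A \emph{soliton} is a function $q=e^{i\vartheta}\la^{-1}Q((x-X)/\la)$. Recall that $Q$ and
$|\nabla Q|$ behave like $|x|^{-1/2}e^{-|x|}$ at infinity. Fix
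$\zeta_1,\dots,\zeta_4\in C_c^\infty(\R^2)$ dual to a basis of the tangent space at $Q$ to
the family of solitons, and let $\zeta_i^q=e^{i\vartheta}\la^{-1}\zeta_i((x-X)/\la)$.

\begin{lemma}[G-N inequality with mass defect]\label{mod}
There is $c_0>0$ with the following property. If $f\in H^1(\R^2)\setminus\{0\}$,
$\theta=M-\|f\|_2^2\ge0$ and $E(f)\le c_0\|\nabla f\|_2^2$, then there is a soliton $q$, of
width $\la\asymp\|\nabla f\|_2^{-1}$, such that $\langle f-q,\zeta_i^q\rangle=0$ for all $i$ and
\begin{equation}\label{stab}
\theta+\|f-q\|_\la^2\le C\la^2E(f).
\end{equation}
Moreover, every soliton $\tilde q$ with $\|f-\tilde q\|_2\le c_0$ satisfies
\begin{equation}\label{near}
\|q-\tilde q\|_2+\la^2\|\nabla^2(q-\tilde q)\|_2\le C\|f-\tilde q\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
By the variational characterization of $Q$ and the implicit function theorem (see
\cite{MR}), we may assume, after applying the symmetries, that $f=Q+\eps$ with
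$\eps$ small in $H^1$ and orthogonal to the $\zeta_i$. By \eqref{GN}, $\theta\le CE(f)$.
If $\mathcal B$ is the Hessian of $E+\frac12\|\cdot\|_2^2$ at $Q$, then
\[
E(f)-\tfrac12\theta=\tfrac12\mathcal B(\eps)+O(\|\eps\|_{H^1}^3),\qquad
2\langle\eps,Q\rangle=-\theta-\|\eps\|_2^2 .
\]
On $Q^\perp$ the form $\mathcal B$ is coercive modulo the tangent space to the solitons
\cite{W2}. Hence $\mathcal B(\eps)\ge c\|\eps\|_{H^1}^2-C\langle\eps,Q\rangle^2$, and
\eqref{stab} follows. Finally, $\tilde q$ is close to $Q$, and its parameters are
controlled by the numbers $\langle Q-\tilde q,\zeta_i\rangle=\langle f-\tilde q,\zeta_i\rangle$.
\end{proof}

We shall view a subcritical solution $u$ in a moving frame, setting
\[
u(t,x)=e^{i(x_1/2-t/4)}\,v(t,x-te_1).
\]
Then $v$ solves \eqref{nls} in $\Omega_t=\Omega-te_1$. We write
\[
G(t)=E(v(t)),\qquad j=j(v),\qquad \Pi(t)=\int j .
\]
We have $\partial_t|v|^2=-2\operatorname{div}j$. For a smooth field $Z(t,x)$, bounded with its
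derivatives, the local conservation of momentum gives
\begin{equation}\label{vir}
\begin{split}
\frac d{dt}\int Z\cdot j={}&\int\partial_tZ\cdot j
+2\operatorname{Re}\int\partial_kZ_l\,\partial_kv\,\partial_l\bar v
-\frac12\int|v|^4\operatorname{div}Z\\
&-\frac12\int|v|^2\Delta\operatorname{div}Z-\int_{\partial\Omega_t}\dn\,Z\cdot n ,
\end{split}
\end{equation}
where $n$ is the outer normal. The motion of the boundary does not contribute,
since $j$ vanishes there. As $G+\frac12\Pi_1=E(u)-\frac18\|u\|_2^2$ is constant,
\begin{equation}\label{GP}
\Pi'=-\int_{\partial\Omega_t}\dn\,n,\qquad G'=\frac12\int_{\partial\Omega_t}\dn\,n_1 .
\end{equation}

While Lemma~\ref{mod} applies, we write $v=q+\eps$, where $q$ has $C^1$ parameters
$\la,X,\vartheta$. In our situation the supports of the $\zeta_i^q$ lie inside $\Omega_t$.
Differentiating the orthogonality conditions, one obtains as usual
\begin{equation}\label{modeq}
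|\la'|+|X'|+\la|\vartheta'-\la^{-2}|\le C\la^{-1}\|\eps\|_\la\le C\sqrt G .
\end{equation}
Moreover, setting $G_r=G+\la^{-2}e^{-r/\la}$, we see from \eqref{stab} that
\begin{equation}\label{tail}
\int_{|x-X|>r}\Big(|\nabla v|^2+\frac{|j|}\la+\frac{|v|^2}{\la^2}\Big)\le CG_r,\qquad
\int_{|x-X|>r}|v|^4\le C\la^2G_r^2 .
\end{equation}

\section{Statement of the main results}
Let $\Omega_0$ be a domain with compact smooth boundary that coincides with
$\{x_2>0\}$ in the square $(-2,2)^2$. For a small nonnegative $g\in C^\infty(\R)$ supported
in $[0,1/2]$, we consider the smooth domain
\[
\Omega=\Omega_0\cup\{x:\ -g(x_1)<x_2\le0\}.
\]
Note that $0\in\partial\Omega$.

\begin{theorem}[exterior domains]\label{ext}
Assume that $\Omega_0$ contains the half-plane $\{x_2>0\}$. There exist $g$, arbitrarily
small in any prescribed $C^n$ norm, and a solution $u\in C([0,T);H^1_0(\Omega))$ of
\eqref{nls}, with $T<\infty$ and $\|u\|_2^2=M$, such that as $t\to T$
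\[
|u(t)|^2\,dx\rightharpoonup M\delta_0,\qquad \|\nabla u(t)\|_2\ge e^{c/(T-t)}
\quad\text{for some }c>0 .
\]
\end{theorem}

\begin{theorem}[bounded domains]\label{bdd}
Assume that $\Omega_0$ is bounded. There exists $g$, arbitrarily small in any
prescribed $C^n$ norm, such that either \eqref{nls} has a solution as in
Theorem~\ref{ext}, or it has solutions of mass $M$ that blow up at both ends of
arbitrarily short time intervals.
\end{theorem}

The function $g$ depends on a small constant $\kappa\in(0,1/10)$ and a large constant $R$.

\begin{definition}\label{wall}
Let $A=R^{3-\kappa/2}$ and, for large integers $k$,
\[
a_k=A^{-k},\qquad \rho_k=\log(1/a_k),\qquad \ell_k=k^{-2},\qquad
t_k=(R+R^3)\sum_{i>k}\ell_i .
\]
Fix a smooth nonincreasing function $D$ on $[-R,0]$, constant near the endpoints, with
\begin{equation}\label{D}
D(0)=1,\qquad D(s)\ge\tfrac12(1-s)^\kappa,\qquad -\frac{D'(s)}{D(s)}\le\frac\kappa{1-s}.
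\end{equation}
We parametrize the \emph{$k$-th cell} $[t_k,t_{k-1}]$ by $t=t_k+(s+R)\ell_k$, with
$s\in[-R,R^3]$, and there we set $g(t)=\rho_ka_kD_k(s)$. Here $D_k=D$ on $[-R,0]$. On
$[0,1/R]$, $g$ increases by a smooth step of fixed shape to the value
$d_k=\rho_{k-1}a_{k-1}D(-R)$, which it keeps for $s\in[1/R,R^3]$. For $t\le0$ we set $g=0$.
\end{definition}

On the $k$-th cell $|g^{(n)}|\le C_{R,n}k^{2n+1}A^{-k}$, so $g$ is smooth and vanishes
to infinite order at $0$. Multiplying it by a cutoff equal to $1$ near $0$, we make it
as small as required, and in particular $\|g\|_{C^6}\le1/4$. The cells with large $k$ are
unchanged.

We close this section with the fact that distinguishes the two theorems.

\begin{lemma}[unique continuation]\label{ucp}
Let $u$ solve the equation in \eqref{nls} on $(t_-,t_+)\times\{x_2>y_0\}$, with $t_\pm$
finite. Assume that, for every $y>y_0$, $u(t)$ is bounded in $H^1(\{x_2>y\})$, is
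continuous in $L^2(\{x_2>y\})$, and tends to zero in the latter space as
$t\to t_\pm$. Then $u=0$ for $x_2>y_0$.
\end{lemma}

\begin{proof}
We use \cite[Lemma 2.1]{KPV}: there is $\epsilon_0>0$ such that, if
$f\in C([t_-,t_+];L^2(\R^2))$ solves $(i\partial_t+\Delta+\mathcal V)f=F$ with $f(t_\pm)=0$,
$F\in L^1_tL^2_x$ and $\|\mathcal V\|_{L^1_tL^\infty_x}\le\epsilon_0$, then
\begin{equation}\label{kpv}
\sup_t\|e^{\beta x_2}f(t)\|_2\le C\|e^{\beta x_2}F\|_{L^1_tL^2_x},
\end{equation}
with $C$ independent of $\beta$.

Let $f=\chi(x_2)u$, where $\chi$ is a smooth step supported in $(y_0,\infty)$. Then
$f\in L^\infty_tH^1$ and $(i\partial_t+\Delta)f\in L^\infty_tL^2$. Let $f_K$ be its
Littlewood--Paley piece of frequency $K\ge1$. The $L^4$ Strichartz estimate on
time intervals of length $1/K$ (a device from \cite{BGT2}) gives
$\|f_K\|_{L^4_{t,x}}\le CK^{-3/4}$. Hence $\|f_K\|_{L^4_tL^\infty_x}\le CK^{-1/4}$ and
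$f\in L^4_tC_0(\R^2)$. By dominated convergence,
\[
\Psi(y)=\int_{t_-}^{t_+}\sup_{x_2>y}|u|^2\,dt
\]
is continuous on $(y_0,\infty)$ and tends to zero at infinity.

Suppose $\Psi(y)\le\epsilon_0$, and let $\chi$ pass from $0$ to $1$ in $[y,y']$. Then \eqref{kpv}
applies with $\mathcal V=|u|^2\mathbf 1_{x_2>y}$ and $F=[\Delta,\chi]u$, and its right-hand side is
$O(e^{\beta y'})$. Letting $\beta\to\infty$ and then $y'\to y$, we get $\Psi(y)=0$. Thus $\Psi$
takes no value in $(0,\epsilon_0]$, and so it vanishes identically.
\end{proof}

\section{A general amplification argument}
Both theorems rest on the following description of the passage through one cell.
Let $\gamma_k=a_k/\ell_k$. We say that a subcritical solution satisfies $(H_k)$ if, at time
$t_k$, Lemma~\ref{mod} applies to $v$ and
\[
R^{\kappa/4}a_k\le\la\le R^\kappa a_k,\qquad |X|\le Ra_k,\qquad \sqrt G\le R^{\kappa-3}\gamma_k .
\]

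\begin{proposition}\label{main}
If $\kappa$ is small and $R$ is large, there is $k_1$ such that, for $k>k_1$, every
subcritical solution that satisfies $(H_k)$ also satisfies $(H_{k-1})$. Moreover,
throughout the $k$-th cell,
\begin{equation}\label{apriori}
G\le R\gamma_k^2,\qquad \la+|X|\le C_Ra_k .
\end{equation}
\end{proposition}

The proof requires four lemmas, in which $(H_k)$ is assumed and the index $k$ is
dropped from $a,\rho,\ell,\gamma,d$. We choose first $\kappa$, then an integer $N$, then $R$.
Constants denoted by $c,C$, or implicit in $\lesssim$, depend only on $\Omega_0$ and, once it
has been fixed, on $\kappa$. The symbol $o(1)$ refers to $k\to\infty$ with $\Omega$ fixed, and is
uniform in the solution. Note that $\rho\to\infty$ and $\ell\to0$, and that both are $a^{o(1)}$.

Let $\phi_0$ be smooth and radially nondecreasing, equal to $|x|^2/2$ for $|x|\le1/2$ and
constant for $|x|\ge1$. With $X_0=X(t_k)$, set
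\[
V=\int\phi_0(x-X_0)|v|^2,\qquad J=\int\nabla\phi_0(x-X_0)\cdot j,\qquad W_0=\frac12\int|x|^2Q^2 .
\]
We regard
\[
\hat\la=\la/a,\qquad \hat G=G/\gamma^2,\qquad \hat V=V/a^2,\qquad \hat J=J/(a\gamma)
\]
as functions of $s$. By the conservation of mass and \eqref{ban},
\begin{equation}\label{VJ}
\hat V'=2\hat J,\qquad \hat J^2\le C\hat G\hat V .
\end{equation}

\begin{lemma}[balance laws]\label{bal}
Assume that $\hat G\le R$ on $[-R,\bar s]$. There is a continuous nondecreasing function
$\nu$, with $\nu(-R)=0$, such that the following hold on this interval.
\begin{itemize}
\item[(i)] $\hat G(s)=\hat G(-R)-\frac12\int_{-R}^s(D_k'/D_k)\,d\nu+o(1)$.
\item[(ii)] $|\hat J(s)-\hat J(-R)+\nu(s)|\le C\int_{-R}^s\hat G+o(1)$.
\item[(iii)] $|\Pi|\le R^{-5/2}\gamma$. If $s\le1$, then $|X-X_0|\le a/R$ and
$\hat V=W_0\hat\la^2+O(R^{-2})$.
\item[(iv)] $\hat\la\le D_k$. If $\hat\la\le D_k/40$ on $[s_1,s_2]$, then
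$\nu(s_2)-\nu(s_1)\le C\int_{s_1}^{s_2}\hat G+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{modeq} and continuity, the decomposition $v=q+\eps$ persists, with
$\la+|X|\le C_Ra$ and $\|\eps\|_\la\le a^{2-o(1)}$. If $r\ge\max(a,10\rho\la)$, then
$G_r\le G+a^6$. Suppose that $Z$ vanishes on such a disc $B(X,r)$, and that
$|Z|+|\partial_tZ|+|\nabla Z|+\la^2|\nabla^3Z|\le C$. Then \eqref{vir} and \eqref{tail} give, on
any subinterval,
\begin{equation}\label{flux}
\Big|\int\!\!\int_{\partial\Omega_t}\dn\,Z\cdot n\,dt\Big|\le C\int G\,dt+O(a^{5/2}).
\end{equation}
Take for $Z$ an extension of $n$, multiplied by a nonnegative weight that vanishes for
$|x|\le\sqrt a/2$ and is comparable to $\min(|x|,1)$ for $|x|\ge\sqrt a$. We obtain
\begin{equation}\label{far}
\int\!\!\int_{\partial\Omega_t\cap\{|x|\ge\sqrt a\}}\dn\min(|x|,1)\,dt\le C\int G\,dt+O(a^{5/2}).
\end{equation}
On this part of the boundary, $|n_1|+|\nabla\phi_0(x-X_0)|\lesssim\min(|x|,1)$. On the
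remaining part, $x_2=-g(t+x_1)$ and $|g'|+|g''|\le a^{1-o(1)}$. Since $g(t)\ge\rho a$, there
we have
\[
n_1=-g'(t)+O(a^{5/4}),\qquad (x-X_0)\cdot n=(1+o(1))\,g(t).
\]
Define
\[
d\nu=\frac{g(t)}{a\gamma}\Big(\int_{\partial\Omega_t\cap\{|x|<\sqrt a\}}\dn\Big)dt .
\]
For $Z=\nabla\phi_0(x-X_0)$, the interior terms in \eqref{vir} add up to
$4G+O(G+a^6)$. Since $\hat J$ is bounded by \eqref{VJ}, this shows first that $\nu\le C_R$,
and then proves (ii). Statement (i) follows from \eqref{GP}, since the right-hand side of
\eqref{far} is $o(\gamma^2)$.

In the same way, $|\Pi-\Pi(t_k)|\le\gamma\nu/\rho+o(\gamma)=o(\gamma)$, while
$|\Pi(t_k)|\lesssim R^{\kappa-3}\gamma$ by \eqref{ban}. The vector
$\int\nabla\phi_0(x-X_0)|v|^2$ equals $M(X-X_0)+o(a)$, and its derivative is $2\Pi+o(\gamma)$.
As $V=W_0\la^2+\frac M2|X-X_0|^2+o(a^2)$, we obtain (iii).

Next, $\eps=-q$ on a disc of radius $\la$ at distance $(1+o(1))g(t)$ from $X$. Hence
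$ce^{-3g/(2\la)}\le a^{2-o(1)}$, which gives $g\ge\rho\la$, that is, $\hat\la\le D_k$. For the last
claim, apply \eqref{flux} to $Z=-g(t)\chi_1(x/g(t))\chi_2(x)e_2$. Here $\chi_1$ passes from $0$ to
$1$ in $\frac12\le|x|\le\frac34$, and $\chi_2$ is a cutoff to the unit disc. This field
vanishes on $B(X,g/4)$, where $g/4\ge10\rho\la$, and $Z\cdot n\ge0$ on $\partial\Omega_t$.
\end{proof}

\begin{lemma}[compression]\label{comp}
The bounds \eqref{apriori} hold on the whole cell. Moreover $\hat G\le C$ on $[0,R^3]$,
and at $s=2/R$ we have $\hat\la\le C$ and $\hat J\le-c$.
\end{lemma}

\begin{proof}
Let $\epsilon=R^{-5/2}$, and consider $s\le0$ such that $\hat G\le R$ up to $s$. By (i) and \eqref{D},
\begin{equation}\label{Gnu}
\hat G(s)\le\frac{\kappa\,\nu(s)}{1-s}+2R^{2\kappa-6},\qquad
\int_{-R}^s\hat G\le\kappa\,\nu(s)+\epsilon .
\end{equation}
The second bound uses Fubini's theorem and $(s-s')/(1-s')\le1$. Since
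$|\hat J(-R)|\le\epsilon$, for small $\kappa$ statement (ii) yields
\begin{equation}\label{Jnu}
\tfrac12\nu-C\epsilon\le-\hat J\le2\nu+C\epsilon .
\end{equation}
In particular $\hat V'\le C\epsilon$, so $\hat V\le CR^{2\kappa}$. Inserting \eqref{Gnu} and \eqref{Jnu}
in \eqref{VJ}, we find
\begin{equation}\label{nuV}
\nu(s)\le\frac{C\kappa\,\hat V(s)}{1-s}+C\epsilon .
\end{equation}
Hence $\hat G\le CR^{2\kappa}<R$, and all these bounds hold up to $s=0$. By (iii) and (iv),
$\hat V(0)\le2W_0$, and so $\hat G(0)\le C$.

Suppose that $\hat\la\le D/40$ on $[s_1,s_2]\subset[-R,0]$. By (iv) and \eqref{Gnu},
$\nu(s_2)\le2\nu(s_1)+C\epsilon$. Then \eqref{Jnu} and \eqref{nuV} give
\begin{equation}\label{keep}
\hat V(s_2)\ge(1-C\kappa)\hat V(s_1)-CR\epsilon\ge\tfrac12\hat V(s_1)-R^{-1}.
\end{equation}
The constants so far do not depend on $\kappa$, and we now fix $\kappa$.

Define $s_*$ by $(1-s_*)^\kappa=400$, so that $D\ge200$ on $[-R,s_*]$. Let $s_1$ be the
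last point of $[-R,s_*]$ at which $\hat\la\ge5$. It exists by $(H_k)$. Either $s_1=s_*$, or
\eqref{keep} applies on $[s_1,s_*]$. In both cases $\hat V(s_*)\ge10W_0$, so that
\[
8W_0\le\hat V(s_*)-\hat V(0)\le|s_*|\,(4\nu(0)+C\epsilon).
\]
Since $s_*$ does not depend on $R$, we get $\nu(0)\ge c$, and so $\hat J(0)\le-c$.

For $s\ge0$ we have $D_k'\ge0$, and (i) gives $\hat G\le\hat G(0)+o(1)$ up to the end of the
cell. Subtracting the identities that gave (ii) at $s=0$ and $s=2/R$, we get
$\hat J(2/R)\le\hat J(0)+C/R+o(1)$. The bound on $\hat\la$ follows from \eqref{modeq}.
\end{proof}

From now on we work in the \emph{free flight} $2/R\le s\le R^3$, whose initial time we
call $t_\circ$. In the disc $\{|x|\le\sqrt a\}$ the boundary is then the line $x_2=-d$, and
\[
d\gtrsim R^{3+\kappa/2}\rho a,\qquad G\lesssim\gamma^2,\qquad \la\lesssim R^3a .
\]
We have no lower bound on $\la$, so all errors must be summable over the dyadic values
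of $\la$. For this reason we localize at a radius $r(t)$ that shrinks with $\la$:
\[
\eta=(\rho\la/d)^{1/2}\lesssim R^{-\kappa/4},\qquad r=\eta d,\qquad \delta=\la\gamma .
\]
Observe that $\delta+r\gamma+\la/r\le\eta$ and $|r'|\lesssim r\gamma/\la$. Since $r/\la=\rho/\eta$ and
$\la\ge\eta^2a$, for large $R$ we have
\begin{equation}\label{tail2}
e^{-r/(8\la)}\le\la^{10},\qquad G_{r/8}\lesssim\gamma^2 .
\end{equation}

Let $\phi$ be the radial function with $\phi(0)=0$ and radial derivative
$r\,b(|x|/r)\,\tilde b(|x|/d)$. Here $b$ is smooth and nondecreasing, is the identity on
$[0,1]$ and is constant on $[2,\infty)$, while $\tilde b$ decreases from $1$ to $0$ in
$[\frac14,\frac12]$. Thus $\phi=|x|^2/2$ for $|x|\le r$, and
\begin{equation}\label{phi}
\begin{gathered}
-C\eta\le\nabla^2\phi\le C,\qquad |\Delta^2\phi|\lesssim r^{-2},\\
|\nabla\phi|+r|\partial_r\nabla\phi|\lesssim r,\qquad \phi+r|\partial_r\phi|\lesssim rd,
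\end{gathered}
\end{equation}
where $\partial_r$ is the derivative in the parameter $r$. On $B(X,\la)$ the map
$Y\mapsto\int\nabla\phi(x-Y)|v|^2$ equals $M(X-Y)+o(\la)$, with differential $-M+O(\delta^2)$.
Let $Y(t)$ be its unique zero there, and define
\[
W=\int\phi(x-Y)|v|^2,\qquad P=\int\nabla\phi(x-Y)\cdot j,\qquad p=P/\sqrt W .
\]
Then $W=(W_0+o(1))\la^2$, and $|p|\lesssim\gamma$ by \eqref{ban}. Since
$|P-J|\lesssim|Y-X_0|\,|\Pi|+\la\gamma^2$, Lemma~\ref{comp} gives
\begin{equation}\label{p0}
p(t_\circ)\le-c\gamma .
\end{equation}

\begin{lemma}[convexity of the width]\label{conv}
In the free flight there is a continuous function $\Eb$, with $0\le\Eb\lesssim\gamma^2$, such that
\begin{gather}
(\sqrt W)'=p+o(\gamma),\qquad \sqrt W\,p'\ge4\Eb-C\eta\gamma^2,\label{convex}\\
(M-\|v\|_2^2)+\|\eps\|_2^2\lesssim\la^2(\Eb+p^2+|\Pi|^2).\label{defect}
\end{gather}
Moreover $\eps=\eps_1+\eps_2$ on $B(X,r/3)$, where
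\begin{equation}\label{split}
\|\eps_1\|_\la^2\lesssim\la^2\Eb,\qquad \|\eps_2\|_2+\la^2\|\nabla^2\eps_2\|_2\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
All errors below are estimated by \eqref{tail}, \eqref{tail2} and \eqref{phi}.
Differentiating $W$ and the equation that defines $Y$, we get
\[
W'=2P+O(rd\la\gamma^3),\qquad Y'=2\Pi/M+O(\la\gamma^2).
\]
Let $f=\chi v$, where $0\le\chi\le1$ is a cutoff equal to $1$ on $B(Y,r/2)$ and supported in
$B(Y,r)$. Apply \eqref{vir} to $Z=\nabla\phi(x-Y)$, which vanishes on the boundary. Since
$\|\nabla f\|_2^2=\int\chi^2|\nabla v|^2-\int\chi\Delta\chi\,|v|^2$, we find
\[
P'\ge4E(f)-2|\Pi|^2/M-C\eta\gamma^2 .
\]
We now remove the motions of translation and dilation, setting
\[
\psi=\frac\Pi M\cdot(x-Y)+\frac P{2W}\,\phi(x-Y),\qquad \Eb=E(e^{-i\psi}f)\ge0 .
\]
Expanding the square and using the definition of $Y$,
\[
\Eb=E(f)-\frac{|\Pi|^2}{2M}-\frac{P^2}{4W}+O(\eta\gamma^2)\lesssim\gamma^2 .
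\]
Hence $P'\ge4\Eb+P^2/W-C\eta\gamma^2$, and \eqref{convex} follows.

Lemma~\ref{mod}, applied to $e^{-i\psi}f$, gives a soliton $q^\flat$ with
\[
\theta+\|e^{-i\psi}f-q^\flat\|_\la^2\lesssim\la^2\Eb,\qquad
\theta=M-\|f\|_2^2\ge(M-\|v\|_2^2)+\|(1-\chi)v\|_2^2 .
\]
Thus the local quantity $\Eb$ controls all the mass discarded by the cutoff. The width
of $q^\flat$ is comparable to $\la$, and its centre is within $C\la$ of $Y$. Therefore
$(e^{i\psi}-1)q^\flat$ is $O(\la|p|+\la|\Pi|)$ in the norm $\|\cdot\|_2+\la^2\|\nabla^2\cdot\|_2$. It
follows that $\|v-q^\flat\|_2^2$ is bounded by the right-hand side of \eqref{defect}, and
\eqref{near} gives \eqref{defect}. Finally, take $\eps_1=f-e^{i\psi}q^\flat$ and
$\eps_2=e^{i\psi}q^\flat-q$. Then \eqref{split} follows from \eqref{near} and $\la|\nabla\psi|\lesssim1$.
\end{proof}

By \eqref{convex} the width is almost convex, but it might still come to rest. The next
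lemma excludes this. We divide its proof into four steps.

\begin{lemma}[rebound]\label{reb}
There is $c_2>0$, independent of $R$, such that $p\ge c_2\gamma$ for some $s\in[2/R,R]$.
\end{lemma}

\begin{proof}
Let $N$ be large, $h_n=4^{-n}$ for $N\le n\le2N$, and $c_2=h_{2N}^{2/3}$. Assume by
contradiction that $p<c_2\gamma$ on the whole interval.

\medskip\noindent\emph{Step 1: stopping times.}
Let $\alpha_n$ be the first time after $t_\circ$ at which $p=-h_n^{2/3}\gamma$. Before it, $\sqrt W$
decreases with speed at least $\frac12h_n^{2/3}\gamma$. Since $W>0$, this time exists, and
$\alpha_n-t_\circ\le C_N\ell$. Set
\[
\Lambda_n=\sqrt{W(\alpha_n)},\qquad \beta_n=\alpha_n+h_n^{-1/2}\Lambda_n/\gamma,\qquad
I_n=[t_\circ,\beta_n],\qquad \tau_n=h_n\Lambda_n^2 .
\]
The $\Lambda_n$ decrease, so $\tau_{n+1}\le\tau_n/4$. For large $R$, \eqref{convex} and a
continuity argument show that
\begin{equation}\label{slow}
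|p|\le2h_n^{2/3}\gamma,\qquad \sqrt W=(1+O(h_n^{1/6}))\Lambda_n\qquad\text{on }[\alpha_n,2\beta_n-\alpha_n].
\end{equation}
Let $I_n'=[t_\circ,2\beta_n-\alpha_n]$ and $\sigma_n=\tau_n/\la^2$, so that $\sigma_n\lesssim h_n$ on $I_n'$.
Using $\sqrt W$ as the variable of integration before $\alpha_n$, and \eqref{slow} after it, we get
\begin{equation}\label{sums}
\int_{I_n'}\sigma_n\frac{\gamma\,dt}\la\lesssim h_n^{1/3},\qquad
\int_{I_n'}\eta\,\frac{\gamma\,dt}\la\le C_NR^{-\kappa/4},\qquad
\int_{I_n'}\la^{1/2}\frac{\gamma\,dt}\la=o(1).
\end{equation}
Integrating \eqref{convex}, we obtain, for large $R$ and with a constant independent of $N$,
\begin{equation}\label{mor}
\int_{I_n'}\frac{\Eb}\la\,dt\lesssim\gamma .
\end{equation}

\medskip\noindent\emph{Step 2: an energy averaged in time.}
We first pass to a fixed domain. Let $\mathcal T=(\partial_2\xi,-\partial_1\xi)$, where $\xi$ is
$x_2+g(x_1)$ times a cutoff to the unit disc. This field is divergence free and tangent
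to $\partial\Omega$. Let $\Phi_t:\Omega_{t_\circ}\to\Omega$ be its flow, with $\Phi_{t_\circ}(x)=x+t_\circ e_1$. It
preserves area, and $\Phi_t(x)=x+te_1$ for $|x|\le\sqrt a$. Put $\omega=\la^{-2}$,
$\NN(z)=|z|^2z$ and
\[
z(t,x)=e^{-i\int_{t_\circ}^t\omega}\,v(t,\Phi_t(x)-te_1).
\]
We multiply $q$ and $\eps$ by the same phase, without changing notation. Then
\begin{equation}\label{zeq}
i\partial_tz=H(t)z+\omega z-\NN(z),\qquad z(t)\in H^1_0(\Omega_{t_\circ}),
\end{equation}
where $H(t)$ is the pull-back of the symmetric operator $-\Delta-i(e_1-\mathcal T)\cdot\nabla$.
The coefficients of the form of $H(t)+\Delta$ are bounded, together with their time
derivatives, and those of second order are $O(t-t_\circ)=o(1)$. They are supported in
$\{|x|\ge\sqrt a\}$, where the $H^1$ norm of $z$ is $O(\gamma)$.

By \eqref{stab} and \eqref{modeq}, $\|z-q\|_\la+\la^2\|\partial_tq\|_\la\lesssim\delta$. Since
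$-\Delta q+\omega q=\NN(q)$, equation \eqref{zeq} gives
$|\langle\partial_tz,h\rangle|\lesssim\la^{-2}\delta\|h\|_\la$ for $h\in H^1_0(\Omega_{t_\circ})$. Hence, if
$0\le t'-t\le\tau=\sigma\la^2$ with $\sigma\le1$,
\begin{equation}\label{incr}
\|z(t')-z(t)\|_\la\lesssim\delta,\qquad \|z(t')-z(t)\|_2^2\lesssim\sigma\delta^2 .
\end{equation}

For any function $F$ of time, write $F_\tau(t)=\tau^{-1}\int_t^{t+\tau}F$. Define
\[
L=\tfrac12\langle H_\tau z_\tau,z_\tau\rangle+\tfrac12\omega_\tau\big(\|z_\tau\|_2^2-\|v\|_2^2\big)
-\tfrac14\|z_\tau\|_4^4 ,
\]
and let $L_n$ correspond to $\tau=\tau_n$. Averaging \eqref{zeq} and using
$\langle iz_\tau',z_\tau'\rangle=0$, we find
\begin{align*}
L'={}&\tfrac12\langle H_\tau'z_\tau,z_\tau\rangle+\langle H_\tau z_\tau-(Hz)_\tau,z_\tau'\rangle\\
&+\tfrac12\omega_\tau'\big(\|z_\tau\|_2^2-\|v\|_2^2\big)+\langle\omega_\tau z_\tau-(\omega z)_\tau,z_\tau'\rangle\\
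&+\langle\NN(z)_\tau-\NN(z_\tau),z_\tau'\rangle ,
\end{align*}
where $z_\tau'=(z(t+\tau)-z(t))/\tau$. The first line is $O(\gamma^2)$, by the properties of $H$.
The second line contains the variance of $z$ and the covariance of $\omega$ and $z$ over
$[t,t+\tau]$. By \eqref{incr} and $|\omega'|\lesssim\gamma/\la^3$, it is $O(\sigma\gamma^3/\la)$.

\medskip\noindent\emph{Step 3: one of the $L_n$ is almost constant.}
We claim that
\begin{equation}\label{total}
\sum_{n=N}^{2N}\int_{I_n}|L_n'|\,dt\lesssim\gamma^2 .
\end{equation}
Cover $\bigcup I_n$ by consecutive intervals $U$, each of length $\la^2$ (evaluated at its
left endpoint), and let $U'$ be $U$ doubled to the right. On $U'$, $\la$ and $r$ vary by a
factor $1+O(\delta)$ and $X$ varies by $O(\la\delta)$. We may thus fix a cutoff $\chi_0$,
independent of $t\in U'$, equal to $1$ on $B(X,r/8)$ and supported in $B(X,r/3)$. By
\eqref{tail2},
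\[
|z|\lesssim\la^{-1}(\chi_0^3+\mu),\qquad \mu(t):=\la\|z-q\|_\infty+\la .
\]
The mean of $\mu$ over $U'$ is at most $\la^{1/2}$. Indeed, rescale so that $\la$ becomes $1$.
Then $z-q$ is $O_m(\delta)$ in $L^m_x$ for every $m\in[2,\infty)$. By the local theory, iterated
over $U'$, its norm in $L^4_tC^{1/10}$ is at most a fixed power of $1/\la$. It suffices to
interpolate with $m$ large, recalling that $\delta\le\la$.

By Taylor's formula, $|\NN(z)_\tau-\NN(z_\tau)|$ is bounded by a constant times the mean of
$(|z|+|z_\tau(t)|)\,|z-z_\tau(t)|^2$ over $[t,t+\tau]$. Let
$B(t,\tau')=\|\chi_0(z(t+\tau')-z(t))\|_2^2$. From \eqref{incr} and the inequality
$\|h\|_3^3\lesssim\|h\|_2^2\|\nabla h\|_2$, we get
\begin{equation}\label{cubic}
|\langle\NN(z)_\tau-\NN(z_\tau),z_\tau'\rangle|\lesssim\mu_\tau\frac{\gamma^3}\la
+\frac\gamma{\la\tau}\Big(B(t,\tau)+\frac1\tau\int_0^\tau B(t,\tau')\,d\tau'\Big).
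\end{equation}
The function $e=\chi_0(z-q)=\chi_0\eps$ satisfies $\|\partial_te-i\Delta e\|_2\lesssim\delta/\la^2$. We estimate
its increments by this equation at frequencies $|\xi|\le\tau^{-1/2}$, and by the triangle
inequality at the other frequencies. For $\tau'\le\tau$ this gives
\[
\frac1\tau\int_UB(t,\tau')\,dt\lesssim\frac1{\la^2}\int_{U'}(\sigma\delta^2+K_\sigma)\,dt,\qquad
K_\sigma=\int\min(\sigma^{-1},\sigma\la^4|\xi|^4)\,|\mathcal Fe(\xi)|^2d\xi ,
\]
where $\mathcal F$ is the Fourier transform. Since $\sigma_{n+1}\le\sigma_n/4$, we have
$\sum_n\min(\sigma_n^{-1},\sigma_n\la^4|\xi|^4)\lesssim\la^2|\xi|^2$. Summing over the $n$ such that $I_n$
meets $U$, and using \eqref{split},
\[
\sum_nK_{\sigma_n}\lesssim\la^2\Eb+\delta^2\sum_n\sigma_n .
\]
The left-hand side of \eqref{total} is therefore at most a constant times
\[
\gamma\int_{\bigcup I_n'}\frac{\Eb}\la\,dt
+\gamma^2\sum_n\int_{I_n'}\Big(1+(\sigma_n+\la^{1/2})\frac\gamma\la\Big)dt .
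\]
The $I_n'$ have a common left endpoint and length $o(1)$, so \eqref{total} follows from
\eqref{sums} and \eqref{mor}. We can thus fix $n$ such that $L=L_n$ varies by at most
$C\gamma^2/N$ on $I_n$. We write $h=h_n$, $\tau=\tau_n$ and $\sigma=\sigma_n$.

\medskip\noindent\emph{Step 4: conclusion.}
At time $t_\circ$ we have $L=E(z_\tau)+O(h\gamma^2)+o(\gamma^2)$. For $F=z$ and $F=z_\tau$ we have
$\|\nabla\phi(\cdot-Y)\cdot\nabla F\|_2\lesssim1$. Hence \eqref{incr} and an integration by parts give
\[
\int\nabla\phi(x-Y)\cdot j(z_\tau)=P+O(h^{1/2}\delta),\qquad
\int|\nabla\phi(x-Y)|^2|z_\tau|^2\lesssim\la^2 .
\]
Since $\|z_\tau\|_2^2\le M$, \eqref{ban} and \eqref{p0} show that $L(t_\circ)\ge c\gamma^2$. By Step 3,
for large $N$,
\begin{equation}\label{low}
L\ge c\gamma^2\qquad\text{on }I_n .
\end{equation}

Now let $t\in[\alpha_n,\beta_n]$, where $\sigma\asymp h$. The functional
$S(F)=E(F)+\frac12\omega(t)(\|F\|_2^2-M)$ vanishes at $q=q(t)$, together with its
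differential. By Taylor's formula,
\[
L=\tfrac12\langle S'(z_\tau),z_\tau-q\rangle+\tfrac12\omega\,(M-\|v\|_2^2)+o(\gamma^2).
\]
By \eqref{tail2} we may replace $q$ with $\chi_0q$ in the bracket, so that the test function
belongs to $H^1_0(\Omega_{t_\circ})$. By the average of \eqref{zeq}, we may then replace $S'(z_\tau)$
with $iz_\tau'$. The error is $O(h\gamma^2)$ from the variation of $\omega$, and $o(\gamma^2)$ from
$H+\Delta$ and $\NN$. Now \eqref{incr} and \eqref{defect} give
\[
\|z_\tau'\|_2\lesssim h^{-1/2}\gamma/\la,\qquad
\|z_\tau-q\|_2\lesssim h\delta+\la\,(\Eb+p^2+|\Pi|^2)_\tau^{1/2}.
\]
Using \eqref{slow}, Lemma~\ref{bal}(iii), and \eqref{defect} once more for $M-\|v\|_2^2$, we obtain
\[
L\lesssim h^{-1/2}\gamma\,(\Eb)_\tau^{1/2}+\big(h^{1/6}+h^{-1/2}R^{-5/2}+o(1)\big)\gamma^2 .
\]
For large $N$ and then large $R$, comparison with \eqref{low} yields
$(\Eb)_\tau\ge ch\gamma^2$ on $[\alpha_n,\beta_n]$. Integrating \eqref{convex},
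\[
p(\beta_n+\tau)-p(\alpha_n)\ge\big(ch^{1/2}-C_NR^{-\kappa/4}\big)\gamma .
\]
By \eqref{slow} the left-hand side is at most $3h^{2/3}\gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The bounds \eqref{apriori} are in Lemma~\ref{comp}. Start from the time given by
Lemma~\ref{reb}. As long as $p\ge c_2\gamma/2$, $\sqrt W$ increases with speed at least
$c_2\gamma/4$. Since $\eta$ is proportional to $\la^{1/2}$, \eqref{convex} shows that $p$ can lose at
most
\[
C\int\frac{\eta\gamma^2}\la\,dt\le Cc_2^{-1}R^{-\kappa/4}\gamma .
\]
Hence, for large $R$, $p\ge c_2\gamma/2$ until the end of the cell. Together with \eqref{modeq}
and Lemma~\ref{comp}, this gives at time $t_{k-1}$
\[
cc_2R^3a_k\le\la\le CR^3a_k,\qquad |X|\le CR^3a_k,\qquad \sqrt G\le C\gamma_k .
\]
Since $R^3a_k=R^{\kappa/2}a_{k-1}$ and $\gamma_k\le2R^{\kappa/2-3}\gamma_{k-1}$, condition $(H_{k-1})$ holds
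if $R$ is large.
\end{proof}

\section{Proof of the main results}
We now apply Proposition~\ref{main} to solutions that start closer and closer to the
origin. For large $m$, let $u_m$ be the subcritical solution determined by
\[
v_m(t_m,x)=\chi\big(x/g(t_m)\big)\,\la^{-1}Q(x/\la),\qquad \la=R^{\kappa/2}a_m ,
\]
where $0\le\chi\le1$ equals $1$ on $B(0,1/4)$ and is supported in $B(0,1/2)$. Since
$g(t_m)/\la\ge\frac12R^{\kappa/2}\rho_m$, we have $G(t_m)\le a_m^6$ and $\|u_m\|_2^2\to M$. Thus
$(H_m)$ holds. By induction, $u_m$ satisfies $(H_k)$ and \eqref{apriori} for $k_1<k\le m$.

By \eqref{modeq}, along a subsequence the parameters $\la_m,X_m$ converge locally
uniformly on $(0,t_{k_1})$ to continuous functions $\la\ge0$ and $X$, with
\begin{equation}\label{lim}
\la(t_k)\ge a_k,\qquad \la+|X|\le C_Ra_k\quad\text{on the $k$-th cell}.
\end{equation}
On compact subsets of the open set $\mathcal O=\{t:\la(t)>0\}$, the $u_m$ are bounded in
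$H^1_0(\Omega)$. No mass escapes to infinity: applying \eqref{ban} to a cutoff at radius
$K$, we see that the mass of $v_m$ outside $B(0,2K)$ is $O(1/K)$, uniformly in $m$
and $t$. A further subsequence therefore converges in $L^2$ at a dense set of times in
$\mathcal O$. By the local theory it converges at all times of $\mathcal O$, and the limit
$u\in C(\mathcal O;H^1_0(\Omega))$ is a solution of \eqref{nls} of mass $M$.

By weak lower semicontinuity, for $t\in\mathcal O$ in the $k$-th cell there is a soliton
$q(t)$, of width $\la(t)$ and centre $X(t)$, such that
\begin{equation}\label{limdec}
\|v(t)-q(t)\|_{\la(t)}\le C_R\,\la(t)\gamma_k .
\end{equation}
Hence, as $t\in\mathcal O$ approaches $0$ or a zero of $\la$, we have
$\|\nabla u(t)\|_2\asymp1/\la(t)\to\infty$, and the whole mass concentrates at $te_1+X(t)$.

\begin{proof}[Proof of Theorem \ref{bdd}]
Suppose that $\mathcal O$ contains an interval $(0,T]$. By \eqref{lim},
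$|u(t)|^2dx\rightharpoonup M\delta_0$ as $t\to0$. On the $k$-th cell,
$\|\nabla u(t)\|_2\ge c_RA^k$ and $t\ge1/k$, so $\|\nabla u(t)\|_2\ge e^{c/t}$ for small $t$. Then
$\bar u(T-t)$ is a solution with the properties listed in Theorem~\ref{ext}.

Otherwise the zeros of $\la$ accumulate at $0$. For large $k$, the component $(t_-,t_+)$
of $\mathcal O$ that contains $t_k$ has zeros of $\la$ as endpoints, and $t_+\to0$ as
$k\to\infty$. The solution $u$ blows up at both ends of it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
The previous argument did not use the boundedness of $\Omega$, so it suffices to exclude
its second case. Let $(t_-,t_+)$ be one of those components, and let $k$ be the smallest
index with $t_k\in(t_-,t_+)$. We may take $k$ as large as we wish. Since $t_+\le t_{k-1}$,
\eqref{lim} gives
\[
y_0:=\max\{0,X_2(t_-),X_2(t_+)\}\le C_Ra_k .
\]
The half-plane $\{x_2>y_0\}$ is contained in $\Omega$. By \eqref{limdec} and $\la(t_\pm)=0$, the
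hypotheses of Lemma~\ref{ucp} hold. Hence $v(t_k)$ vanishes on this half-plane.

On the other hand, by \eqref{lim} the $L^2$ norm of $q(t_k)$ on $\{x_2>y_0\}$ is bounded
below by a positive constant depending only on $R$. For large $k$ this contradicts
\eqref{limdec}.
\end{proof}

\end{document}
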